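\documentclass[a4paper,10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumitem}
\usepackage[left=3.1cm,right=3.1cm,top=3.5cm,bottom=3.3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{counterexample}{Counterexample}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\sphere}{S^{d-1}}
\newcommand{\Proj}{\mathbf{P}^{d-1}_{\R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Coul}{\mathcal{C}}
\newcommand{\Sets}{\mathscr{X}}
\newcommand{\Harm}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lip}{\mathrm{Lip}}

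\title[Exponential approximation of symmetrizations]{Exponential approximation of symmetrizations\\ by Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60D05 (52A40, 60J05)}

\begin{document}

\begin{abstract}
We prove that Steiner symmetrizations driven by a time-homogeneous Markov process converge to the ball at a uniform exponential rate if and only if the process has a spectral gap on the sphere. No continuity or recurrence is assumed. We also give a criterion for almost-sure convergence that contains the theorem of Dekeyser and Van Schaftingen, and that is necessary for Feller processes and in the plane. The main tool is a sharp inequality: a uniformly random Steiner symmetrization in $\R^d$ multiplies the excess moment of inertia by at most $1-1/d$ on average. It leads to a proof of Klartag's conjecture that $Cd\log(1/\eps)$ symmetrizations bring any convex body within $\eps$ of a ball. Finally, along every sequence of directions, the symmetrizations of a measurable or compact set converge up to rotations.
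\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Approximation by Markov processes}

Let $d\ge2$ and let $m$ be the Lebesgue measure on $\R^d$. The Steiner symmetrization $X^u$ of a set $X$ in the direction $u\in\Proj$ replaces each section of $X$ parallel to $u$ by the segment of the same length centered on $u^\perp$. If the directions are varied enough, the successive symmetrizations $X^{u_1\dots u_n}$ should approach the centered ball $X^\star$ that has the measure of $X$. This can fail for a dense sequence of directions \cite{BBGV}. It holds almost surely for independent directions under mild conditions \cite{Mani,VS,Volcic,BF}; see \cite{KS} for related operations.

Let $(S_n)_{n\ge1}$ be a time-homogeneous Markov process on $\Proj$ with transition function $P$. We write $\Prob_s$ and $\E_s$ for the process \emph{starting at $s$}, in which $S_1$ has distribution $P_s$. We call $s$ \emph{discriminating} if, for every set $X$ of finite measure with $m(X\Delta X^\star)>0$, there is $j$ such that $\Prob_s(m(X\Delta X^{S_j})>0)>0$. Our starting point is the following result.

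\begin{theorem}[Dekeyser and Van Schaftingen \cite{DVS}]\label{thm:DVS}
Assume that some $s_\star\in\Proj$ satisfies:
\begin{enumerate}[label=(\roman*)]
\item (Recurrence) $s_\star$ is almost surely an accumulation point of $(S_n)$,
\item (Continuity) for every $n$ and every open set $\mathcal O\subseteq(\Proj)^n$, the function $s\mapsto\Prob_s((S_1,\dots,S_n)\in\mathcal O)$ is lower semicontinuous at $s_\star$,
\item (Discrimination) $s_\star$ is discriminating.
\end{enumerate}
Then, for every $X$ of finite measure, $X^{S_1\dots S_n}\to X^\star$ in measure almost surely.
\end{theorem}

These conditions are only sufficient, and they give no rate. For independent and uniformly distributed directions, the known rates are a power of $n$ for general sets \cite{BF} and $e^{-c\sqrt n}$ for convex bodies \cite{Klartag,CD}. Burchard and Fortier asked whether the convergence is exponential and how it depends on the dimension \cite[Section 3]{BF}.

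We determine exactly which Markov processes converge at a uniform exponential rate. Let $\Sets$ be the class of measurable sets whose moment of inertia $I(X)=\int_X|x|^2\,\dif x$ is finite. We use the \emph{asymmetry}
\[ \A(X)=I(X)-I(X^\star), \]
which controls $m(X\Delta X^\star)^2$ by \eqref{eq:measure} below. Let $\sigma$ be the uniform probability on $\sphere$ or on $\Proj$, let $\|\cdot\|$ be the norm of $L^2(\sphere,\sigma)$, and let $\Harm_k$ be the space of spherical harmonics of degree $k$. If $R_u$ is the reflection in $u^\perp$, then $\Pi_u\varphi=(\varphi+\varphi\circ R_u)/2$ is an orthogonal projection that preserves each $\Harm_k$. For a probability $\mu$ on $\Proj$, we set
\[
\gamma_k(\mu)=\min_{\varphi\in\Harm_k,\ \|\varphi\|=1}\int\|\varphi-\Pi_u\varphi\|^2\,\mu(\dif u),
\qquad \gamma(\mu)=\inf_{k\ge1}\gamma_k(\mu).
\]
The \emph{spectral gap} $\gamma(\mu)$ is thus the best constant in the inequality
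\begin{equation}\label{eq:poincare}
\gamma(\mu)\|\varphi\|^2\le\int\|\varphi-\Pi_u\varphi\|^2\,\mu(\dif u)\qquad\text{for }\int\varphi\,\dif\sigma=0 .
\end{equation}
The process enters only through its occupation measures $\mu^\ell_s=\frac1\ell\sum_{j=1}^\ell\Prob_s(S_j\in\cdot\,)$.

\begin{theorem}\label{thm:exp}
For every transition function $P$ on $\Proj$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item (Spectral gap) there exists $\ell\ge1$ such that $\inf_{s}\gamma(\mu^\ell_s)>0$,
\item (Exponential convergence) there exist $C>0$ and $\theta\in(0,1)$ such that, for every $s\in\Proj$, every $X\in\Sets$ and every $n$,
\[ \E_s\,\A(X^{S_1\dots S_n})\le C\theta^n\A(X). \]
\end{enumerate}
In that case, for every initial distribution and every $X\in\Sets$, the measure $m(X^{S_1\dots S_n}\Delta X^\star)$ almost surely tends to $0$ exponentially fast.
\end{theorem}

The sets need not be convex or bounded, and the transition function may be discontinuous, singular or deterministic. If no rate is required, it is enough to control one degree $k$ at a time.

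\begin{theorem}\label{thm:as}
Let $(S_n)$ be a time-homogeneous Markov process with any initial distribution. Assume that, almost surely, for every $k\ge1$ there exists $\ell\ge1$ such that
\begin{equation}\label{eq:series}
\sum_{n\ge1}\gamma_k(\mu^\ell_{S_n})=+\infty .
\end{equation}
Then, almost surely, $X^{S_1\dots S_n}\to X^\star$ in measure for every $X$ of finite measure. The assumption is satisfied in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item almost surely, $(S_n)$ has a discriminating accumulation point, which may be random, at which all the maps $s\mapsto\mu^\ell_s$ are weakly continuous,
\item the process is stationary and $S_1$ is almost surely discriminating,
\item $d=2$ or $P$ is weak Feller, and $X^{S_1\dots S_n}\to X^\star$ in measure $\Prob_s$-almost surely for every $s$ and every $X$ of finite measure.
\end{enumerate}
\end{theorem}

By the portmanteau theorem, case (a) contains Theorem~\ref{thm:DVS}. Since $\Proj$ is compact, it also removes the recurrence assumption for weak Feller processes: \emph{such a process converges from every starting point if and only if every point is discriminating}. Case (b) requires no continuity. By case (c), condition \eqref{eq:series} characterizes convergence from every starting point for Feller processes and for all processes in the plane. When $d\ge3$ and $P$ is not Feller, we only prove that it is sufficient.

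\subsection{Sharp rates}

The proof of Theorem~\ref{thm:exp} relies on the case of uniformly distributed directions, for which we find the best constant.

\begin{theorem}\label{thm:sharp}
For every $X\in\Sets$,
\[ \int_{\Proj}\A(X^u)\,\sigma(\dif u)\le\Bigl(1-\frac1d\Bigr)\A(X). \]
Equality holds for every ball, whatever its center, and for every convex set when $d=2$. No other distribution of $u$ gives a smaller constant.
\end{theorem}

Independent uniform directions therefore satisfy $\E\,\A(X^{S_1\dots S_n})\le(1-1/d)^n\A(X)$, which answers the question of Burchard and Fortier. The inequality extends to nonnegative functions by integration over their level sets. The factor $1-1/d$ was known for Minkowski symmetrization, which acts linearly on support functions \cite{Klartag,CD}. The rate $e^{-c\sqrt n}$ in those papers comes from comparing the two symmetrizations.

Klartag proved that $Cd^4\log^2(1/\eps)$ Steiner symmetrizations bring a convex body within $\eps$ of a ball, and he conjectured that $Cd\log(1/\eps)$ suffice \cite[Theorem 1.5 and the discussion after it]{Klartag}. We prove this conjecture. Here $B_r$ is the centered ball of radius $r$.

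\begin{theorem}\label{thm:klartag}
There is a numerical constant $C$ such that, for every $d\ge2$, every $\eps\in(0,1/2)$ and every convex body $K\subset\R^d$ with $m(K)=m(B_1)$, there exist $n\le Cd\log(1/\eps)$ directions for which
\[ B_{1-\eps}\subseteq K^{u_1\dots u_n}\subseteq B_{1+\eps}. \]
\end{theorem}

\subsection{Arbitrary sequences}

Without any assumption on the directions, the limit need not be a ball and need not exist. Bianchi, Burchard, Gronchi and Vol\v ci\v c asked whether the symmetrizations of a compact set always converge \emph{in shape}, that is, up to rotations \cite[Problem 6.2]{BBGV}. Ulivelli recently proved this for convex bodies, with further information on the rotations \cite{Ulivelli}. We remove the convexity assumption.

\begin{theorem}\label{thm:shape}
For every sequence $(u_n)$ in $\Proj$ and every set $X$ of finite measure, there are rotations $Q_n$ such that $Q_n(X^{u_1\dots u_n})$ converges in measure. If $X$ is nonempty and compact, and the symmetrizations are defined with closed segments, the same statement holds for the Hausdorff distance.
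\end{theorem}

\subsection{Organization of the paper}

In Section~\ref{sec:uniform} we compute the mean decrease of the asymmetry and prove Theorem~\ref{thm:sharp}. Section~\ref{sec:markov} contains the proof of Theorem~\ref{thm:exp}, through an estimate for arbitrarily dependent directions. Theorems~\ref{thm:as} and~\ref{thm:shape} are proved in Section~\ref{sec:norate}, and Theorem~\ref{thm:klartag} in Section~\ref{sec:convex}. We end with examples. Cap symmetrizations and polarizations, which are also studied in \cite{DVS}, are not considered here.

\section{Uniformly distributed directions}\label{sec:uniform}

Steiner symmetrization preserves measure, inclusion and convexity. It is nonexpansive for the distance $m(E\Delta F)$ and jointly continuous in the set and the direction. The successive symmetrizations of a given set form a relatively compact family for this distance \cite[Section 3.1]{DVS}. Moments of this kind are a standard way to monitor symmetrizations \cite{Volcic,BF,DVS}, because
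\[ D_u(X)=I(X)-I(X^u)=\A(X)-\A(X^u)\ge0 . \]

If $X^\star=B_r$ with $r>0$, then $\A(X)=\int_{X\Delta B_r}\bigl||x|^2-r^2\bigr|\,\dif x$. By concavity, we have $r^2-|x|^2\ge\frac{2r^2}{d}\bigl(1-m(B_{|x|})/m(X)\bigr)$ on $B_r$. Integrating over $B_r\setminus X$, which has measure $m(X\Delta X^\star)/2$, we get
\begin{equation}\label{eq:measure}
m(X\Delta X^\star)^2\le 4d\,r^{-2}m(X)\,\A(X).
\end{equation}

Let $\omega_d$ be the area of $\sphere$, and set $\Coul(E,F)=\omega_d^{-1}\int_E\int_F|x-z|^{2-d}\,\dif z\,\dif x$.

\begin{proposition}\label{prop:drop}
For every $X\in\Sets$,
\[ \int D_u(X)\,\sigma(\dif u)\ge\frac1d I(X)-\frac12\Coul(X,X), \]
with equality when $X$ is convex.
\end{proposition}

\begin{proof}
Let $J\subset\R$ have finite length $L$, and let $F(t)$ be the length of $J\cap(-\infty,t)$. Since $0\le F'\le1$,
\[ \int_J\int_J|t-t'|\,\dif t\,\dif t'=2\int_\R F(L-F)\ge2\int_\R F(L-F)F'=\frac{L^3}3, \]
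with equality for intervals. The centered interval of length $L$ has second moment $L^3/12$. Applying this to the sections of $X$ parallel to a unit vector $u$, we obtain
\[ D_u(X)\ge\int_X(x\cdot u)^2\,\dif x-\frac14\int_X\int_\R|t|\,\mathbf 1_X(x+tu)\,\dif t\,\dif x, \]
with equality if $X$ is convex. The mean of $(x\cdot u)^2$ is $|x|^2/d$. In polar coordinates around $x$, the mean of the inner integral is $2\omega_d^{-1}\int_X|x-z|^{2-d}\,\dif z$.
\end{proof}

For convex sets, the last computation is the classical formula for the integral of the third power of chord lengths, and the inequality used below is the extremal property of the ball for that integral; see \cite[Section 8.6]{SW}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The equality case of Proposition~\ref{prop:drop}, applied to $X^\star$, gives $\frac12\Coul(X^\star,X^\star)=\frac1dI(X^\star)$. The Riesz rearrangement inequality \cite[Theorem 3.7]{LL} gives $\Coul(X,X)\le\Coul(X^\star,X^\star)$. Hence $\int D_u(X)\,\sigma(\dif u)\ge\A(X)/d$, as required. The Riesz inequality is an equality for balls, and for all sets when $d=2$.

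For any probability $\mu$, there is a unit vector $z$ with $\int(z\cdot u)^2\mu(\dif u)\le1/d$. The ball $X=z+B_1$ satisfies $\A(X^u)=(1-(z\cdot u)^2)\A(X)$, which proves the last assertion.
\end{proof}

\section{Exponential convergence of Markov processes}\label{sec:markov}

\subsection{A weighted distance}

Fix $\rho\ge0$. For $E,F\in\Sets$ we define
\[ w(x)=\bigl||x|^2-\rho^2\bigr|,\qquad\delta(E,F)=\int_{E\Delta F}w,\qquad W(E)=\delta(E,B_\rho). \]
Since $W(E)=\int_E(|x|^2-\rho^2)\,\dif x-\int_{B_\rho}(|x|^2-\rho^2)\,\dif x$, we have
\begin{equation}\label{eq:W}
W(E)-W(E^u)=D_u(E),\qquad W(E)-W(E^\star)=\A(E).
\end{equation}
Our aim is to show that a symmetrization which decreases $W$ by a small fraction moves the set by a small fraction of $W$ in the distance $\delta$.

Given a unit vector $u$, we write $x=y+tu$ with $y\in u^\perp$. Let $Z=Z^u$ be a set whose section above $y$ is $(-a,a)$, where $a=a(y)$. On each line, this section minimizes the integral of $t^2-a^2$ among all sets, and the sections of $E$ and $E^u$ have the same length. Therefore
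\begin{equation}\label{eq:line}
D_u(E)\le\int_{E\Delta Z}|t^2-a^2|\,\dif x,\qquad\text{with equality if }Z=E^u .
\end{equation}
The contribution of the line above $y$ to $W(Z)$ is
\begin{equation}\label{eq:Wy}
W_y(Z)=\begin{cases}
\frac23(a-b)^2(a+2b)&\text{if }|y|\le\rho,\text{ where }b=\sqrt{\rho^2-|y|^2},\\[2pt]
\frac23a^3+2ah&\text{if }|y|>\rho,\text{ where }h=|y|^2-\rho^2 .
\end{cases}
\end{equation}
In the first case $w=|t^2-b^2|$ on the line, and in the second case $w=t^2+h$.

\begin{lemma}\label{lem:elementary}
If $a,b\ge0$, $0<\kappa\le1/2$ and $T=\{t\in\R:|t^2-a^2|\le\kappa|t^2-b^2|\}$, then
\[ \int_T|t^2-b^2|\,\dif t\le48\sqrt\kappa\,(a-b)^2(a+b). \]
\end{lemma}

\begin{proof}
Let $e=|a-b|$. For $t\in T$, the triangle inequality gives $|t^2-b^2|\le2e(a+b)$. Hence $z=\bigl||t|-a\bigr|$ satisfies
\[ z\max(a,z)\le|t^2-a^2|\le2\kappa e(2a+e)\le6\kappa e\max(a,e). \]
Thus $z\le6\kappa e$ if $a\ge e$, and $z^2\le6\kappa e^2$ otherwise. In both cases $z\le6\sqrt\kappa\,e$, so that $T$ has length at most $24\sqrt\kappa\,e$.
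\end{proof}

\begin{lemma}\label{lem:near}
If $E,Z\in\Sets$, $Z=Z^u$ and $0<\kappa\le1/2$, then
\[ D_u(E)\le\kappa^{-1}\delta(E,Z)+72\sqrt\kappa\,W(Z). \]
\end{lemma}

\begin{proof}
In \eqref{eq:line}, the points where $w>\kappa|t^2-a^2|$ contribute at most $\kappa^{-1}\delta(E,Z)$. The other points satisfy $|t^2-b^2|\le\kappa|t^2-a^2|$, where we put $b=0$ if $|y|>\rho$. By Lemma~\ref{lem:elementary} with $a$ and $b$ exchanged, and by \eqref{eq:Wy}, their contribution on each line is at most $72\sqrt\kappa\,W_y(Z)$.
\end{proof}

The converse estimate fails near $u^\perp$, where mass can be moved at little cost. For $0<\eps\le1/2$, we isolate the region
\[ \Sigma_u=\{y+tu:|y|>\rho,\ |t|\le\eps|y|\}. \]
For a Lipschitz function $\chi$ on $\sphere$, let $\|\chi\|_\Lip$ be the sum of its supremum norm and its Lipschitz constant, and set
\[ \nu_E(\chi)=\int_{E\setminus B_\rho}\chi(x/|x|)\,w(x)\,\dif x . \]

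\begin{lemma}\label{lem:move}
Let $E\in\Sets$ and $\eta\ge\eps^{-4}D_u(E)+\eps W(E)$. Then, with a numerical constant $C$,
\[ \int_{(E\Delta E^u)\setminus\Sigma_u}w\le C\eta\qquad\text{and}\qquad|\nu_E(\chi)-\nu_{E^u}(\chi)|\le C\|\chi\|_\Lip\,\eta . \]
\end{lemma}

\begin{proof}
We take $Z=E^u$ in \eqref{eq:line}. The points of $E\Delta E^u$ where $|t^2-a^2|>\eps^4w$ contribute at most $\eps^{-4}D_u(E)$ to the first integral. Consider the remaining points outside $\Sigma_u$. On a line with $|y|\le\rho$, they contribute at most $72\eps^2W_y(E^u)$, by Lemma~\ref{lem:elementary}. On a line with $|y|>\rho$, they satisfy $w\le t^2+|y|^2\le2t^2/\eps^2$, hence $|t^2-a^2|\le2\eps^2t^2$. It follows that $t^2\le2a^2$ and $\bigl||t|-a\bigr|\le3\eps^2a$, so they contribute at most
\[ 12\eps^2a(2a^2+h)\le36\eps^2W_y(E^u). \]
Since $W(E^u)\le W(E)$, the first estimate follows.

It also bounds the part of $\nu_E(\chi)-\nu_{E^u}(\chi)$ that comes from outside $\Sigma_u$. On $\Sigma_u$, we replace $\chi(x/|x|)$ by $\chi(y/|y|)$, with a total error of at most $2\eps\|\chi\|_\Lip W(E)$. It remains to bound the integral over $|y|>\rho$ of
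\[ \biggl|\int_{|t|\le\eps|y|}(\mathbf 1_E-\mathbf 1_{E^u})w\,\dif t\biggr|\le\int_\R(\mathbf 1_E-\mathbf 1_{E^u})(t^2+h)\,\dif t+\int_{|t|>\eps|y|}\mathbf 1_{E\Delta E^u}\,w\,\dif t . \]
The first term on the right is the nonnegative contribution of the line to $D_u(E)$. The second term is controlled by the first estimate.
\end{proof}

\subsection{Contraction along dependent directions}

The next result does not use the Markov property.

\begin{proposition}\label{prop:block}
For every $\ell\ge1$ and $\gamma\in(0,1]$, there exists $c=c(d,\ell,\gamma)\in(0,1)$ with the following property. If $S_1,\dots,S_\ell$ are random directions whose mean distribution $\mu=\frac1\ell\sum_j\Prob(S_j\in\cdot\,)$ satisfies $\gamma(\mu)\ge\gamma$, then for every $X\in\Sets$,
\[ \E\,\A(X^{S_1\dots S_\ell})\le(1-c)\A(X). \]
\end{proposition}

\begin{proof}
Let $p(r)=\sigma\{\omega:r\omega\in X\}$, and consider the radial set $Y=\{x:p(|x|)>1/2\}$. Since $I(Y)\le2I(X)$, we have $Y\in\Sets$. We choose $\rho\ge0$ so that $B_\rho=Y^\star$; then $W(Y)=\A(Y)$. We write
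\[ X_0=X,\quad X_j=X^{S_1\dots S_j},\quad W=W(X),\quad D=\A(X)-\A(X_\ell),\quad\eta=\eps^{-4}D+\eps W . \]
By \eqref{eq:W}, we have $\A(X)\le W$, so it suffices to prove that $\E D\ge cW$. Lemma~\ref{lem:move} applies to each of the $\ell$ steps with this random number $\eta$. An integer $N\ge2$ and a number $\eps$ with $N\eps^2\le1/2$ will be chosen at the end. The constants $C_N$ depend only on $d,\ell,\gamma,N$.

\medskip\noindent\emph{Step 1: the regions $\Sigma_v$ carry little weight.}
By Lemma~\ref{lem:move}, for every Lipschitz function $\chi$ and every $j\le\ell$,
\begin{equation}\label{eq:nu}
|\nu_X(\chi)-\nu_{X_j}(\chi)|\le C\ell\|\chi\|_\Lip\,\eta .
\end{equation}
As $X_j$ is invariant under $R_{S_j}$, we have $\nu_{X_j}(\chi-\Pi_{S_j}\chi)=0$. We apply \eqref{eq:nu} to $\chi-\Pi_{S_j}\chi$, take expectations and average over $j$. This gives
\[ |\nu_X(\mathcal L\chi)|\le C\ell\|\chi\|_\Lip\,\E\eta,\qquad\text{where }\mathcal L\chi=\int(\chi-\Pi_u\chi)\,\mu(\dif u). \]
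The operator $\mathcal L$ preserves each $\Harm_k$, and $\mathcal L\ge\gamma$ on $\Harm_k$ for $k\ge1$.

For $v\in\Proj$, let $\psi_v(\omega)=(1-(\omega\cdot v)^2)^N$. Its mean $\alpha_N$ does not depend on $v$ and tends to $0$ as $N\to\infty$. Inverting $\mathcal L$ on the finite-dimensional space $\Harm_1\oplus\dots\oplus\Harm_{2N}$, we write $\psi_v=\alpha_N+\mathcal L\chi_v$ with $\|\chi_v\|_\Lip\le C_N$. Hence $\nu_X(\psi_v)\le\alpha_NW+C_N\E\eta$ for every $v$. On $\Sigma_v$ we have $\psi_v(x/|x|)\ge(1-\eps^2)^N\ge1/2$. Using \eqref{eq:nu} again, we obtain, simultaneously for all $v$ and all $0\le j\le\ell$,
\[ \int_{X_j\cap\Sigma_v}w\le2\nu_{X_j}(\psi_v)\le2\alpha_NW+C_N(\eta+\E\eta). \]
With $v=S_j$, this and the first estimate of Lemma~\ref{lem:move} give
\[ \delta(X_{j-1},X_j)\le4\alpha_NW+C_N(\eta+\E\eta). \]
Therefore, for $1\le j\le\ell$,
\begin{equation}\label{eq:Theta}
\E\,\delta(X,X_j)\le\Theta:=4\ell\alpha_NW+C_N\E\eta .
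\end{equation}

\medskip\noindent\emph{Step 2: $X$ is close to $Y$.}
The distance $\delta$ is invariant under reflections, so $\delta(X,R_{S_j}X)\le2\delta(X,X_j)$. Hence $\int\delta(X,R_uX)\,\mu(\dif u)\le2\Theta$. Inequality \eqref{eq:poincare} for the function $\omega\mapsto\mathbf 1_X(r\omega)-p(r)$ gives
\[ \gamma\min\{p(r),1-p(r)\}\le2\gamma\,p(r)(1-p(r))\le\frac12\int\sigma\{\omega:r\omega\in X\Delta R_uX\}\,\mu(\dif u). \]
Integrating in $r$ with the weight $\omega_d|r^2-\rho^2|r^{d-1}$, we get $\delta(X,Y)\le\Theta/\gamma$.

\medskip\noindent\emph{Step 3: $Y$ is close to $B_\rho$.}
Since $Y$ is radial, $D_u(Y)$ does not depend on $u$. Theorem~\ref{thm:sharp} thus gives $W(Y)=\A(Y)\le d\,D_u(Y)$ for every $u$. We apply Lemma~\ref{lem:near} with $E=Y$, $Z=X_1$, $u=S_1$ and $\kappa=(144d)^{-2}$, and we take expectations:
\[ W(Y)\le\frac d\kappa\,\E\,\delta(Y,X_1)+\frac W2\le\frac{2d\Theta}{\kappa\gamma}+\frac W2 . \]
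As $W\le\delta(X,Y)+W(Y)$, there is a constant $C_d$, depending only on $d$, such that
\[ W\le\frac{C_d}\gamma\Theta=\frac{C_d}\gamma\bigl(4\ell\alpha_NW+C_N\eps W+C_N\eps^{-4}\E D\bigr). \]
We first choose $N$ large, and then $\eps$ small, so that the first two terms on the right sum to at most $W/2$. This gives $\E D\ge cW$.
\end{proof}

\subsection{Necessity of the spectral gap}

Near the ball, Steiner symmetrization acts to first order as $\Pi_u$. For a continuous function $\varphi$ on $\sphere$ and small $\lambda>0$, let
\[ X_\lambda(\varphi)=\{x:|x|^2<1+\lambda\varphi(x/|x|)\}. \]

\begin{lemma}\label{lem:linear}
If $\varphi\ne0$ is continuous and has mean zero, then for all $u_1,\dots,u_n$,
\[ \lim_{\lambda\to0}\frac{\A(X_\lambda(\varphi)^{u_1\dots u_n})}{\A(X_\lambda(\varphi))}=\frac{\|\Pi_{u_n}\cdots\Pi_{u_1}\varphi\|^2}{\|\varphi\|^2}. \]
\end{lemma}

\begin{proof}
Fix $u$ and $\tau>0$. For $|y|\le1-\tau$, let $b=\sqrt{1-|y|^2}$. Up to a set of length $o(\lambda)$, uniformly in $y$, the section of $X_\lambda(\varphi)$ above $y$ is the interval with endpoints $\pm\bigl(b+\lambda\varphi(y\pm bu)/(2b)\bigr)$. The sections of $X_\lambda(\varphi)^u$ and $X_\lambda(\Pi_u\varphi)$ therefore differ by $o(\lambda)$. These two sets agree outside the shell $\bigl||x|^2-1\bigr|\le\lambda\|\varphi\|_\infty$. For small $\lambda$, the part of the shell where $|y|>1-\tau$ has measure at most $C\lambda\sqrt\tau$. As $\tau$ is arbitrary, $m(X_\lambda(\varphi)^u\Delta X_\lambda(\Pi_u\varphi))=o(\lambda)$. By nonexpansiveness and induction,
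\[ m\bigl(X_\lambda(\varphi)^{u_1\dots u_n}\Delta X_\lambda(\psi)\bigr)=o(\lambda),\qquad\text{where }\psi=\Pi_{u_n}\cdots\Pi_{u_1}\varphi . \]
Take $\rho=1$. This symmetric difference lies in the shell, where $w=O(\lambda)$. Thus
\[ W(X_\lambda(\varphi)^{u_1\dots u_n})=W(X_\lambda(\psi))+o(\lambda^2)=\tfrac14\omega_d\lambda^2\|\psi\|^2+o(\lambda^2). \]
The same formula holds for $n=0$. Since $\varphi$ has mean zero, $m(X_\lambda(\varphi))=m(B_1)+O(\lambda^2)$, so that $W(X_\lambda(\varphi)^\star)=o(\lambda^2)$. We conclude by \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Assume (i). By the Markov property, Proposition~\ref{prop:block} applies conditionally to each successive block of $\ell$ directions. Hence $\E_s\A(X^{S_1\dots S_n})\le(1-c)^{\lfloor n/\ell\rfloor}\A(X)$, which is (ii). For an arbitrary initial distribution, we condition on $S_1$. If $\theta<\theta'<1$, the series $\sum_n\theta'^{-n}\A(X^{S_1\dots S_n})$ then has finite expectation, and the last assertion follows from \eqref{eq:measure}.

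Assume (ii), and choose $\ell$ with $C\theta^\ell\le1/4$. Let $\varphi$ be a spherical harmonic of positive degree with $\|\varphi\|=1$. By Lemma~\ref{lem:linear} and Fatou's lemma, $\E_s\|\Pi_{S_\ell}\cdots\Pi_{S_1}\varphi\|^2\le1/4$. Since the projections are contractions,
\[ \frac12\le\E_s\|\varphi-\Pi_{S_\ell}\cdots\Pi_{S_1}\varphi\|\le\sum_{j=1}^\ell\E_s\|\varphi-\Pi_{S_j}\varphi\|\le\ell\Bigl(\int\|\varphi-\Pi_u\varphi\|^2\mu_s^\ell(\dif u)\Bigr)^{1/2}. \]
Therefore $\gamma(\mu^\ell_s)\ge1/(4\ell^2)$ for every $s$.
\end{proof}

\section{Convergence without a rate}\label{sec:norate}

\subsection{Almost-sure convergence}

We use a reformulation of two known results.

\begin{proposition}[\cite{CD,BGG}]\label{prop:universal}
For a sequence $(u_n)$ in $\Proj$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item for every $j$ and every $X$ of finite measure, $X^{u_j\dots u_n}\to X^\star$ in measure,
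\item for all $j,k\ge1$ and every $\varphi\in\Harm_k$, we have $\Pi_{u_n}\cdots\Pi_{u_j}\varphi\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Minkowski symmetrization $K\mapsto(K+R_uK)/2$ acts on support functions as $\Pi_u$. Every spherical harmonic is a difference of support functions, and $L^2$ convergence of uniformly bounded support functions is uniform. So (ii) says that every tail of the sequence sends every convex body to a centered ball by Minkowski symmetrization. This is equivalent to the same property for Steiner symmetrization of convex bodies \cite{CD}, and of compact sets \cite{BGG}, in the Hausdorff distance. Hausdorff convergence of Steiner symmetrizations implies convergence in measure \cite[Lemma 3.1]{BBGV}, and the converse holds for convex bodies. Density and nonexpansiveness extend the convergence from compact sets to sets of finite measure.
\end{proof}

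\begin{proof}[Proof of Theorem~\ref{thm:as}]
We apply to the projections a summation argument of the kind used in \cite{BF,DVS}. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $S_1,\dots,S_n$. Fix $j,k,\ell$ and $\varphi\in\Harm_k$, and put $\varphi_n=\Pi_{S_n}\cdots\Pi_{S_j}\varphi$ for $n\ge j$. Then $\|\varphi_n-\varphi_{n+1}\|^2=\|\varphi_n\|^2-\|\varphi_{n+1}\|^2$. For $1\le i\le\ell$, the function $\varphi_{n+i}$ lies in the range of $\Pi_{S_{n+i}}$, so
\[ \|\varphi_n-\Pi_{S_{n+i}}\varphi_n\|^2\le\|\varphi_n-\varphi_{n+i}\|^2\le\ell\bigl(\|\varphi_n\|^2-\|\varphi_{n+\ell}\|^2\bigr). \]
We condition on $\mathcal F_n$, average over $i$ and sum over $n$, and find
\[ \E\sum_{n\ge j}\gamma_k(\mu^\ell_{S_n})\|\varphi_n\|^2\le\ell^2\|\varphi\|^2 . \]
As $\|\varphi_n\|$ is nonincreasing, $\varphi_n\to0$ almost surely on the event \eqref{eq:series}. We let $j,k,\ell$ vary and let $\varphi$ run through a basis of $\Harm_k$. Proposition~\ref{prop:universal} then gives the first assertion.

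We next claim that, if $s$ is discriminating and $k\ge1$, then $\gamma_k(\mu^\ell_s)>0$ for some $\ell$. Otherwise, the kernels of the corresponding quadratic forms on $\Harm_k$ are nontrivial and decrease with $\ell$. So some nonzero $\varphi\in\Harm_k$ is $\Prob_s$-almost surely invariant under every $R_{S_j}$. For small $\lambda$, the set $X_\lambda(\varphi)$ is convex, hence fixed by all the symmetrizations $S_j$, and it is not a centered ball. This contradiction proves the claim.

In case (a), let $s$ be the accumulation point, and let $\ell$ be given by the claim. The function $\gamma_k$ is weakly continuous, so the terms of \eqref{eq:series} do not tend to $0$. In case (b), the Poincar\'e recurrence theorem shows that \eqref{eq:series} holds almost surely on the event $\gamma_k(\mu^\ell_{S_1})>0$. By the claim, the union of these events over $\ell$ has probability one.

In case (c), every point $s$ is discriminating, since a set that is almost surely fixed by all the $S_j$ has a constant orbit. If $P$ is weak Feller, compactness brings us back to case (a).

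Let finally $d=2$. By the Markov property, separability and nonexpansiveness, the sequence $(S_n)_{n\ge2}$ almost surely satisfies the conditions of Proposition~\ref{prop:universal}. On the plane $\Harm_k$, each $\Pi_u$ is the projection onto a line, and the lines of $S_n$ and $S_{n+1}$ make the angle $k\beta_n$, where $\beta_n$ is the angle between $S_n$ and $S_{n+1}$. Thus all the tails of $\prod_n|\cos k\beta_n|$ vanish, that is, $\sum_n\sin^2k\beta_n=\infty$. For every unit vector $\varphi\in\Harm_k$,
\[ \sin^2k\beta_{n+1}\le2\|\varphi-\Pi_{S_{n+1}}\varphi\|^2+2\|\varphi-\Pi_{S_{n+2}}\varphi\|^2 . \]
Hence $\E\{\sin^2k\beta_{n+1}\mid\mathcal F_n\}\le4\gamma_k(\mu^2_{S_n})$. L\'evy's conditional Borel--Cantelli lemma, applied separately to even and odd $n$, gives \eqref{eq:series} with $\ell=2$.
\end{proof}

\subsection{Convergence in shape}

For $q\ge1$, a positive definite $q\times q$ matrix $M$ and a set $E$ of finite measure, let
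\[ F_M(E)=\int_{E^q}\exp\Bigl(-\sum_{i,j}M_{ij}\,x_i\cdot x_j\Bigr)\,\dif x_1\cdots\dif x_q . \]
If $m(E),m(E')\le V$, then $|F_M(E)-F_M(E')|\le qV^{q-1}m(E\Delta E')$. Writing $M$ as a sum of positive semidefinite matrices of rank one, we see that the exponential is a product of centered Gaussians of linear combinations of the $x_i$. The Brascamp--Lieb--Luttinger inequality \cite{BLL} states that an integral $\int\prod_lf_l(\sum_ia_{li}x_i)$ does not decrease when the nonnegative functions $f_l$ are all Steiner symmetrized in one direction. Therefore
\begin{equation}\label{eq:BLL}
F_M(E^u)\ge F_M(E).
\end{equation}
The next lemma is in the spirit of Gromov's reconstruction theorem for metric measure spaces.

\begin{lemma}\label{lem:gram}
If $F_M(Y)=F_M(Y')$ for all $q$ and $M$, then $m(Y'\Delta QY)=0$ for some $Q\in O(d)$.
\end{lemma}

\begin{proof}
The exponentials above are positive, vanish at infinity and are stable under products. They separate the points of $(\R^d)^q/O(d)$, because a tuple is determined up to $O(d)$ by its Gram matrix. By the Stone--Weierstrass theorem, the Lebesgue measures on $Y^q$ and $(Y')^q$ have the same image in this quotient. In particular $m(Y)=m(Y')$. Integrating the invariant function $\int_{O(d)}\prod_i\mathbf 1_{QY}(x_i)\,\dif Q$, we get
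\[ \int_{O(d)}m(Y\cap QY)^q\,\dif Q=\int_{O(d)}m(Y'\cap QY)^q\,\dif Q . \]
The integrands are continuous. Taking $q$-th roots and letting $q\to\infty$, we obtain $m(Y)=\max_Qm(Y'\cap QY)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $X_n=X^{u_1\dots u_n}$. By \eqref{eq:BLL}, every sequence $F_M(X_n)$ converges. By Lemma~\ref{lem:gram}, all the accumulation points of the relatively compact sequence $(X_n)$ lie in one orbit of $O(d)$. Each of them is invariant under a reflection, as a limit of such sets, so this is also an orbit of $SO(d)$. The distance from $X_n$ to this orbit therefore tends to $0$.

If $X$ is compact, we pass to parallel sets as in \cite{BBGV}. Fix $r>0$, and let $E_n=X_n+\overline{B_r}$ and $V=m(X+\overline{B_r})$. Since $E_{n+1}\subseteq E_n^{u_{n+1}}$, the sequence $m(E_n)$ is nonincreasing, and $F_M(E_n)-qV^{q-1}m(E_n)$ is nondecreasing by \eqref{eq:BLL}. Hence $F_M(E_n)$ converges. Let $L$ and $L'$ be Hausdorff accumulation points of $(X_n)$. Then $L+\overline{B_r}$ and $L'+\overline{B_r}$ are accumulation points in measure of $(E_n)$ \cite[Lemma 3.1]{BBGV}. By Lemma~\ref{lem:gram}, $L'+\overline{B_r}=Q_rL+\overline{B_r}$ for some $Q_r\in O(d)$. This equality is exact, since both sets are the closures of their interiors. Letting $r\to0$ gives $L'\in O(d)L$. We conclude as before, using the Blaschke selection theorem.
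\end{proof}

\section{Convex bodies in high dimension}\label{sec:convex}

In this section, $c$ and $C$ denote positive numerical constants. A convex body $K$ with $0$ in its interior has a radial function $\varrho_K$ and a support function $s_K$, and we write $M^*(K)=\int s_K\,\dif\sigma$. We use four known results.
\begin{enumerate}[label=(K\arabic*),leftmargin=*]
\item\label{K1} If $m(K)=m(B_1)$, then $3d$ suitable Steiner symmetrizations transform $K$ into a body that lies between $B_{c_0}$ and $B_{C_0}$, with numerical constants $c_0,C_0$ \cite{KM}.
\item\label{K2} For $0<\eps<1/2$, at most $Cd\log(1/\eps)$ suitable Minkowski symmetrizations transform $K$ into a subset of $B_{(1+\eps)M^*(K)}$ \cite[Theorem 1.3]{Klartag}. The same directions work for Steiner symmetrization, because $K^u\subseteq(K+R_uK)/2$.
\item\label{K3} If $F,F'\subseteq\sphere$ are at distance at least $t$, then $\sigma(F)\sigma(F')\le Ce^{-ct^2d}$ \cite{Ledoux}.
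\item\label{K4} If $\varphi=\sum_j\varphi_j$ is real and $\varphi_j\in\Harm_j$, then $\sum_j3^{-j}\|\varphi_j\|^2\le\|\varphi\|^2_{L^{4/3}(\sigma)}$. This is the hypercontractivity of the Poisson semigroup \cite{Beckner}.
\end{enumerate}

The main difficulty is the inner inclusion. A missing cap can have exponentially small volume in $d$, so Theorem~\ref{thm:sharp} alone would need about $d^2\log(1/\eps)$ steps to exclude it. We show that holes are filled faster when they are seen in few directions. For $r>0$, let
\[ h_r(K)=\frac{\int_{B_r\setminus K}(r^2-|x|^2)\,\dif x}{\int_{B_r}(r^2-|x|^2)\,\dif x},\qquad p_r(K)=\sigma\{\varrho_K<r\}. \]
Since $(K\cap B_r)^u\subseteq K^u\cap B_r$, the quantity $h_r\le1$ does not increase under symmetrization. For $0<\tau<1$, we have
\begin{gather}
p_{(1-\tau)r}(K)\le\tau^{-2}h_r(K),\label{eq:ph}\\
h_r(K)<(\tau/4)^{d+1}\ \Longrightarrow\ B_{(1-\tau)r}\subseteq K.\label{eq:inner}
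\end{gather}
To check this, take $r=1$. The probability on $(0,1)$ with density proportional to $(1-t^2)t^{d-1}$ gives to $(1-\tau,1)$ a mass that increases with $d$ and is at least $\tau^2$ for $d=2$. This proves \eqref{eq:ph}. If $B_{1-\tau}\not\subseteq K$, then $K$ lies in a half-space $\{x\cdot\omega\le1-\tau\}$. So $B_{1-\tau/2}\setminus K$ contains a ball of radius $\tau/4$, which proves \eqref{eq:inner}.

\begin{lemma}\label{lem:holes}
Let $d\ge3$ and let $1\le k\le d$ be an integer. If $p_r(K)\le36^{-k}$, then
\[ \int h_r(K^u)\,\sigma(\dif u)\le\Bigl(1-\frac k{6d}\Bigr)h_r(K). \]
\end{lemma}

\begin{proof}
Assume $r=1$. Let $H=B_1\setminus K$ and $W=\int_H(1-|x|^2)\,\dif x$. Under symmetrization in the direction $u$, the quantity $W$ decreases by at least $D_u(B_1\setminus H)$. By Newton's theorem, $\Coul(B_1,H)=\frac1dI(H)+\frac12W$. Since $\frac12\Coul(B_1,B_1)=\frac1dI(B_1)$, Proposition~\ref{prop:drop} gives
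\begin{equation}\label{eq:holedrop}
\int D_u(B_1\setminus H)\,\sigma(\dif u)\ge\frac12\bigl(W-\Coul(H,H)\bigr).
\end{equation}

For $|x|=t$ and $|z|=t'$, the kernel $|x-z|^{2-d}$ acts on $\Harm_j$ as multiplication by
\[ G_j(t,t')=\frac{d-2}{d-2+2j}\,\frac{\min(t,t')^j}{\max(t,t')^{j+d-2}}=\frac{d-2}{2\pi}\,(tt')^{1-d/2}\int_\R\frac{(t/t')^{i\xi}}{a_j^2+\xi^2}\,\dif\xi, \]
where $a_j=j+(d-2)/2$. Let $\Phi(\xi,\omega)=\int_0^1\mathbf 1_H(t\omega)\,t^{d/2+i\xi}\,\dif t$, and let $\Phi_j(\xi)$ be the component of degree $j$ of $\Phi(\xi)=\Phi(\xi,\cdot)$. Then
\[ \Coul(H,H)=\frac{(d-2)\omega_d}{2\pi}\int_\R\sum_{j\ge0}\frac{\|\Phi_j(\xi)\|^2}{a_j^2+\xi^2}\,\dif\xi . \]
The function $\Phi(\xi)$ vanishes outside a set of measure $p_1(K)$. By \ref{K4} and H\"older's inequality, applied to its real and imaginary parts,
\[ \sum_{j<k}\|\Phi_j(\xi)\|^2\le3^kp_1(K)^{1/2}\|\Phi(\xi)\|^2\le\tfrac12\|\Phi(\xi)\|^2 . \]
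It follows that
\[ \sum_{j\ge0}\frac{\|\Phi_j(\xi)\|^2}{a_j^2+\xi^2}\le\frac{\|\Phi(\xi)\|^2}2\Bigl(\frac1{a_0^2+\xi^2}+\frac1{a_k^2+\xi^2}\Bigr). \]
Integrating in $\xi$, we obtain
\[ \Coul(H,H)\le\frac{\omega_d}2\int_{\sphere}\iint(G_0+G_k)(t,t')\,\mathbf 1_H(t\omega)\mathbf 1_H(t'\omega)\,(tt')^{d-1}\,\dif t\,\dif t'\,\sigma(\dif\omega). \]
Pointwise, $G_k\le\frac{d-2}{d-2+2k}G_0$. Each ray meets $H$ in a possibly empty interval $(b,1)$, and
\[ \int_b^1\!\!\int_b^1G_0(t,t')(tt')^{d-1}\,\dif t\,\dif t'=\int_b^1(1-t^2)t^{d-1}\,\dif t . \]
Hence $\Coul(H,H)\le\bigl(1-\frac k{d-2+2k}\bigr)W\le\bigl(1-\frac k{3d}\bigr)W$. We conclude by \eqref{eq:holedrop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klartag}]
It suffices to reach $B_{1-3\eps}\subseteq K\subseteq B_{1+C\sqrt\eps}$ in $Cd\log(1/\eps)$ steps, for $\eps$ smaller than a numerical constant. We always denote the current body by $K$.

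\medskip\noindent\emph{Step 1: most directions are good.}
By \ref{K1}, we may assume $B_{c_0}\subseteq K\subseteq B_{C_0}$. By Theorem~\ref{thm:sharp}, a further $Cd\log(1/\eps)$ steps give $\A(K)\le\eps^7m(B_1)$, and hence $h_1(K)\le d\eps^7$. All these properties persist under symmetrization. If $d=2$, then \eqref{eq:inner} already gives $B_{1-\eps}\subseteq K$, and we go to Step 3. For $d\ge3$, we claim that these properties imply
\begin{equation}\label{eq:start}
p_{1-\eps}(K)\le36^{-k_0},\qquad\text{where }k_0=\lceil\eps^4d\rceil .
\end{equation}
If $\eps^4d\le1$, then $k_0=1$, and \eqref{eq:ph} gives $p_{1-\eps}(K)\le d\eps^5\le\eps$.

If $\eps^4d>1$, let $\tau=\eps^3$. We have $m(K\setminus B_{1+\tau})\le\A(K)/(2\tau)\le m(B_1)/2$ and $m(B_{1-\tau})\le m(B_1)/4$. So $F=\{\varrho_K\ge1-\tau\}$ satisfies $\sigma(F)(1+\tau)^d\ge1/4$. The function $1/\varrho_K$ is $c_0^{-1}$-Lipschitz, so the distance between $F$ and $\{\varrho_K<1-\eps\}$ is at least $c_0\eps/2$. By \ref{K3},
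\[ p_{1-\eps}(K)\le C\exp(\eps^3d-c\eps^2d). \]
Since $\eps^2d>\eps^{-2}$ and $k_0\le2\eps^4d$, this proves \eqref{eq:start} for small $\eps$.

\medskip\noindent\emph{Step 2: the inner inclusion.}
Let $k_j=\min(2^jk_0,d)$ and $r_j=(1-\eps)(1-\eps^2)^j$. The first index $J$ with $k_J=d$ satisfies $J\le C\log(1/\eps)$. We say that stage $j$ is reached when $p_{r_j}\le36^{-k_j}$ holds for $K$ and for all its further symmetrizations. Stage $0$ is reached by Step 1.

At stage $j$, Lemma~\ref{lem:holes} provides at every step a direction that multiplies $h_{r_j}$ by at most $1-k_j/(6d)$. After at most $Cd\bigl(1+k_j^{-1}\log(1/\eps)\bigr)$ steps, we thus have $h_{r_j}\le\eps^436^{-2k_j}$. This bound persists, so stage $j+1$ is reached by \eqref{eq:ph}. As $k_j\ge2^j$ for $j<J$, stage $J$ is reached after $Cd\log(1/\eps)$ steps in total.

From then on, each step multiplies $h_{r_J}$ by at most $5/6$. Another $Cd\log(1/\eps)$ steps give $h_{r_J}<(\eps/4)^{d+1}$. Since $(1-\eps)r_J\ge1-3\eps$, we deduce from \eqref{eq:inner} that $B_{1-3\eps}\subseteq K$.

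\medskip\noindent\emph{Step 3: the outer inclusion.}
Let $\lambda=\sqrt\eps$. Given $\omega\in\sphere$, choose $x\in K$ with $x\cdot\omega=s_K(\omega)$. By convexity, $K$ contains the ball with center $\lambda x$ and radius $(1-\lambda)(1-3\eps)$. Its center is within $\lambda C_0$ of the line $\R\omega$, so
\[ \varrho_K(\omega)\ge\lambda s_K(\omega)+\sqrt{(1-\lambda)^2(1-3\eps)^2-\lambda^2C_0^2}\ge\lambda s_K(\omega)+1-\lambda-C\eps . \]
On the other hand, $\int\varrho_K\,\dif\sigma\le(\int\varrho_K^d\,\dif\sigma)^{1/d}=1$. Hence $M^*(K)\le1+C\sqrt\eps$. By \ref{K2}, a last series of $Cd\log(1/\eps)$ steps gives $K\subseteq B_{1+C\sqrt\eps}$, and the inner inclusion is preserved.
\end{proof}

\section{Examples}

\begin{example}[Doeblin processes and random walks]
Theorem~\ref{thm:sharp} and Lemma~\ref{lem:linear} give $\gamma(\sigma)\ge1/d$. Suppose that, for some $\ell$ and $\beta>0$, the distribution of $S_\ell$ under $\Prob_s$ is at least $\beta\sigma$ for every $s$. Then $\gamma(\mu^\ell_s)\ge\beta/(\ell d)$, and the convergence is exponential. This applies to the random walk considered in \cite{DVS}, where $P_s$ is uniform on a ball of fixed radius around $s$. Indeed, its $\ell$-step density is continuous and positive for large $\ell$.
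\end{example}

\begin{example}[Periodic sequences]
Let $d\ge3$. By theorems of Margulis, Sullivan and Drinfeld (see \cite{Lubotzky}), there are finitely many rotations $g_i$ and $c>0$ such that $\max_i\|\varphi-\varphi\circ g_i\|\ge c\|\varphi\|$ whenever $\varphi$ has mean zero. Write each $g_i$ as a product of reflections, and let $v_1,\dots,v_\ell$ be the distinct directions that occur. By the triangle inequality, the uniform measure on these directions has a spectral gap. Consider the deterministic process that runs cyclically through $v_1,\dots,v_\ell$ and sends every other point to $v_1$. Theorem~\ref{thm:exp} shows that this single periodic sequence sends every $X\in\Sets$ to $X^\star$ at a uniform exponential rate.
\end{example}

\begin{counterexample}
In the plane, every finitely supported measure $\mu$ has $\gamma(\mu)=0$. Indeed, let $\vartheta_1,\dots,\vartheta_\ell$ be the angles of the reflection axes. By Dirichlet's approximation theorem, there is $k\ge1$ for which all the $k\vartheta_j$ are arbitrarily close to $\pi\mathbf Z$, and then $\cos k\vartheta$ is almost invariant under the reflections. So no deterministic transition function in the plane gives a uniform exponential rate. The rotation by an irrational multiple of $\pi$ nevertheless satisfies \eqref{eq:series} with $\ell=2$. The conclusions of Theorems~\ref{thm:exp} and~\ref{thm:as} are therefore not equivalent, even for Feller processes.
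\end{counterexample}

\end{document}
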